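# Momentum Is Necessary: No Stepsize Rule Gives Gradient Descent the Accelerated Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient descent with suitable stepsizes matches Nesterov's method on quadratics, and long steps improve its rate on all smooth convex functions. This paper proves that stepsizes cannot replace momentum, however they are chosen. There is an absolute constant $\alpha>1/2$ such that, for every condition number $\kappa\ge6$, a single smooth strongly convex function forces every real stepsize sequence to use $\Omega(\kappa^\alpha\log(1/\varepsilon))$ steps. The function is fixed before the stepsizes. The bound therefore covers adaptive rules, line searches, random and negative steps, and rules that know the entire objective. For smooth convex functions it gives the error bound $\Omega(T^{-1/\alpha})$ after $T$ steps. The constant obtained is very close to $1/2$. A second construction gives the explicit bound $\Omega(T^{-12/7})$ for deterministic rules that compute nonnegative steps from the values and gradients at their iterates.

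## 1 Introduction

We study the minimization of a convex function $f$ with an $L$-Lipschitz gradient by the iteration

$$x_{t+1}=x_t-h_t\nabla f(x_t).\tag{1.1}$$

When $f$ is $\mu$-strongly convex and $\kappa=L/\mu$, momentum methods reach relative accuracy $\varepsilon$ in $O(\sqrt\kappa\log(1/\varepsilon))$ steps. Without strong convexity their error after $T$ steps is $O(T^{-2})$. Both orders are optimal [2, 3].

Kuruzov, Vyguzov, Dorofeev and Gasnikov [1] obtain the accelerated rate, after a transient, without knowing $L$ or $\mu$. Their method ELENCHUS is built to keep its momentum whenever it corrects a curvature estimate. They motivate this design on one quadratic mode, where frequent resets with fixed coefficients destroy acceleration. This raises a more basic question: could a sufficiently good stepsize controller do without momentum altogether?

Quadratics cannot decide the question. A mode of curvature $\lambda$ is multiplied by $\prod_t(1-h_t\lambda)$, and Chebyshev stepsizes make this product small at the accelerated rate [4]. The exponent $1/2$ comes from the identity

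$$\int_0^\infty\log|1-h\lambda|\,\lambda^{-3/2}\,d\lambda=0\qquad(h>0).\tag{1.2}$$

Each step contracts the modes with $h\lambda<2$ and expands the others. The two effects cancel exactly. If a nonlinearity can reduce the contraction near $\lambda=1/h$ at negligible cost elsewhere, the exponent must increase.

The following calculation suggests how. For a typical mode, about one in $N$ steps of the relevant size has $|1-h\lambda|\le1/N$. A sideways force of relative size $w$ during that step leaves a remainder $Nw$ times larger than the quadratic would. The force also disturbs the mode, so it should act for only about $1/w$ steps. A fixed function cannot know which of the $Nw$ time windows to use, but it can contain one orthogonal component for every guess. Guessing costs a factor $Nw$ in squared distance, and the correct guess gains $(Nw)^2$. The construction below collects this surplus repeatedly, against every schedule.

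### 1.1 Related work

Silver stepsizes achieve $O(\kappa^{0.787}\log(1/\varepsilon))$ steps and the convex rate $O(T^{-1.271})$ [5]. Related schedules appear in [6]. Altschuler and Parrilo show that random arcsine stepsizes attain the fully accelerated asymptotic rate on separable functions [7]. Their analysis uses logarithmic potentials of the same kind as (1.2).

The closest lower bounds concern schedules fixed in advance. Ma and Chen [8] showed that such schedules cannot attain $O(T^{-2})$, and subsequent preprints moved the exponent toward the silver value [9, 10]. These three works are cited from memory, and no proof below depends on them. Their hard function is chosen after the whole schedule is known, so it does not constrain a rule that reacts to the function.

Such rules include Polyak steps, Barzilai–Borwein steps and adaptive gradient descent [11–13]. Worst cases are known for particular rules, such as exact line search [14]. To my knowledge, no earlier bound separates all stepsize rules from momentum.

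Three ingredients are borrowed. The chain in Section 3.1 is a compactly supported variant of the zero-chain of Carmon, Duchi, Hinder and Sidford [15]. The extension argument in Section 3.3 is smooth convex interpolation [16, 17]. The one-sided Huber chain in Section 5 comes from the work on predetermined schedules [8–10].

### 1.2 Contributions and organization

- *One function for all stepsizes.* On a fixed smooth strongly convex function, every real sequence needs $\Omega(\kappa^\alpha\log(1/\varepsilon))$ steps, with $\alpha>1/2$ (Theorem 1).
- *Convex objectives.* No stepsize rule attains the dimension-free rate $T^{-2+o(1)}$ (Corollary 1).
- *An explicit exponent.* Deterministic nonnegative rules without trial evaluations have worst-case error $\Omega(T^{-12/7})$ (Theorem 2).

| Result | Stepsizes | Hard function | Convex rate |
|---|---|---|---|
| Silver steps [5] | fixed in advance | not applicable | $O(T^{-1.271})$ |
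| Lower bounds [8–10] | fixed in advance | depends on the schedule | slower than $T^{-2}$ by a power |
| Theorem 2 | adapted to the iterates | depends on the rule | $\Omega(T^{-12/7})$ |
| Corollary 1 | arbitrary real numbers | one for all rules | $\Omega(T^{-1/\alpha})$, $1/\alpha<2$ |

Sections 2 and 3 describe the stepsize model and the hard objective. Sections 4 and 5 give the two lower bounds. All proofs are in the appendices.

## 2 Problem setting and stepsize model

Objectives are defined on $\mathbb R^d$ or on a separable Hilbert space. Error is measured at the iterates of (1.1), and only the steps taken are counted. Until Section 5, the numbers $h_0,\dots,h_{T-1}$ are arbitrary reals. Zero steps may be deleted.

### 2.1 Deep and prepared steps

Fix a sufficiently large integer $q$ and put

$$K=q^{40},\qquad N=q^{50},\qquad w=q^{-42}.$$

The letters $c,C$ denote positive absolute constants independent of $q$. A constant $C_q$ may depend on $q$.

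For a curvature $\lambda>0$ different from every $1/h_t$, define

$$\theta_t=\frac{h_t\lambda}{1-h_t\lambda},\qquad a_t=|\theta_t|=\Bigl|\frac1{h_t\lambda}-1\Bigr|^{-1}.$$

Thus $a_t$ is large when step $t$ nearly annihilates the mode. Step $t$ is *deep* at $\lambda$ if $a_t\ge N$. It is *prepared* at $\lambda$ if some $s<t$ satisfies

$$a_s\ge K,\qquad\sum_{s<r<t}a_r\le qK.$$

The earlier step $s$ will switch on the sideways force.

Curvatures range over $[\lambda_0,1]$, where $0<\lambda_0\le1/2$. A step is *isolated* if it is deep and unprepared at some curvature in this range. Let $D(\lambda)$ count the steps that are deep at $\lambda$, and let $U(\lambda)$ count the isolated ones among them. Finally, put

$$\mathcal L(\lambda)=\sum_t\log\Bigl(1+\frac{a_t}{qN}\Bigr).$$

### 2.2 Averaging over curvature

For $\alpha\in[1/2,3/4]$ let $d\nu=\lambda^{-1-\alpha}d\lambda$, and let $\bar\nu$ be its restriction to $[\lambda_0,1]$, normalized to mass one. Write $\bar h_t=\min\{|h_t|,1/\lambda_0\}$.

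A positive step is deep on a set of $\nu$-measure about $h_t^\alpha/N$. The next lemma shows that $\mathcal L$ and $U$ are smaller on average by a factor of order $q/\log q$, up to an additive term.

**Lemma 1 (Irregular steps are rare).** *For every stepsize sequence,*

$$\int_{\lambda_0}^1(\mathcal L+U)\,d\nu\le C\lambda_0^{-\alpha}+\frac{C\log q}{qN}\sum_t\bar h_t^\alpha .$$

*Proof.* See Appendix A.

### 2.3 Examples of stepsize rules

**Example 1 (Line searches and randomization).** A rule may evaluate $f$ and $\nabla f$ anywhere, toss coins, or optimize all its future steps. Each run still produces a real sequence $(h_t)$. A bound for all sequences on one function applies to every such run.

**Example 2 (Momentum resets).** For a smooth objective, resetting the momentum point of ELENCHUS to its primal point after each iteration gives (1.1). The stepsizes then come from its backtracking search. Theorem 1 applies to this search and to any replacement for it.

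## 3 Design of the hard objective

Each component of the objective is a small perturbation of $\frac\lambda2\|x\|^2$. Its trajectory passes through *epochs*, and each epoch uses a new block of coordinates. Within an epoch, weak chains record earlier steps until a guessed coordinate switches on the sideways force.

### 3.1 A chain that records a large step

Fix nondecreasing $C^2$ functions $\Psi:\mathbb R\to[0,1]$ and $\Phi:\mathbb R\to[-3,3]$ with the following properties:

- $\Psi=0$ on $(-\infty,1]$ and $\Psi=1$ on $[2,\infty)$.
- $\Phi(v)=v$ on $[-2,2]$, and $\Phi'=0$ outside $(-3,3)$.

For $v\in\mathbb R^n$ and $\sigma\in[0,1]$, define

$$\mathcal C(v;\sigma)=\sigma\Phi(v_1)+\sum_{j=2}^n\Bigl[\Psi(v_{j-1})\bigl(3+\Phi(v_j)\bigr)-\Psi(-v_{j-1})\bigl(3-\Phi(v_j)\bigr)\Bigr].$$

The $j$th bracket has derivative $\Psi(|v_{j-1}|)\Phi'(v_j)$ in $v_j$. Its derivative in $v_{j-1}$ is nonnegative and vanishes unless $1<|v_{j-1}|<2$. Hence, for $\sigma=1$:

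- **(C1)** $0\le\partial_j\mathcal C\le C$, and $\partial_j\mathcal C=0$ if $|v_j|\ge3$.
- **(C2)** For $j\ge2$, $\partial_j\mathcal C=0$ if $|v_{j-1}|\le1$ and $|v_j|\le1$.
- **(C3)** If $j$ is the least index with $|v_j|<2$, then $\partial_j\mathcal C\ge1$.

By (C3), a large step throws some coordinate outward. By (C1), no force then acts on it.

### 3.2 Labels and the sideways force

A *label* is a list $J=(j_1,\dots,j_M)$ of integers, where $M\ge0$ and $1\le j_m\le n_m$. The chain lengths and widths are

$$n_m=2^{M-m}q^{12},\qquad\ell_m=4^{m-M}q^{-18}.$$

Let $Z_J=\mathbb R^{n_1}\oplus\dots\oplus\mathbb R^{n_M}\oplus\mathbb R$, with elements $z=(z_1,\dots,z_M,\zeta)$. Put $v_m=z_m/\ell_m$ and define the switches

$$\sigma_0=1,\qquad\sigma_m=\Psi\bigl(|v_{m,j_m}|-6\bigr).$$

Switch $m$ is zero when the guessed coordinate has magnitude at most $7$, and one when it has magnitude at least $8$. The potential of the label is

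$$\rho_J(z)=\sum_{m=1}^M\frac{20\ell_m^2}{K}\,\mathcal C(v_m;\sigma_{m-1})+w\,\sigma_M\Phi(\zeta).\tag{3.1}$$

The last term is the sideways force. The growing widths allow an epoch to recover after an arbitrarily long stretch without deep steps.

For $p$ in a Euclidean space and $y\in Z_J$, set $P_J(p,y)=\|p\|^2\rho_J(y/\|p\|)$, with $P_J(0,y)=0$.

**Lemma 2 (A small homogeneous perturbation).** *The gradient of $P_J$ is $Cq^{-6}$-Lipschitz, uniformly in $J$. Both $P_J$ and its gradient vanish at the origin.*

*Proof.* See Appendix B.1.

For a potential $\rho$, write $z=y/\|p\|$ and $\delta=2\rho(z)-\langle z,\nabla\rho(z)\rangle$. A gradient step on $\lambda\bigl(\frac12\|p\|^2+\frac12\|y\|^2+\|p\|^2\rho(z)\bigr)$ is

$$p^+=(1-h_t\lambda)(1-\theta_t\delta)\,p,\qquad y^+=(1-h_t\lambda)\|p\|\bigl(z-\theta_t\nabla\rho(z)\bigr).\tag{3.2}$$

In particular,

$$z^+=\pm\frac{z-\theta_t\nabla\rho(z)}{|1-\theta_t\delta|}.\tag{3.3}$$

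### 3.3 Joining the epochs

A *word* is a finite list $\omega=(J_1,\dots,J_E)$ of labels, possibly empty. Its space is $X_\omega=\mathbb R\oplus Z_{J_1}\oplus\dots\oplus Z_{J_E}$. Write $x=(y_0,\dots,y_E)$ and $p_k=(y_0,\dots,y_{k-1})$. For $1\le k\le E$ define

$$\Omega_k=\bigl\{x:\ \|y_i\|\ge2\|p_i\|\ \ (1\le i<k),\quad\|y_k\|\le\|p_k\|,\quad y_i=0\ \ (i>k)\bigr\}.$$

Let $\Omega_{E+1}$ be the set where $\|y_i\|\ge2\|p_i\|$ for all $1\le i\le E$. Put $P_k(x)=P_{J_k}(p_k,y_k)$ and $P_{E+1}=0$.

**Proposition 1 (One component).** *For every word there is a $\frac12$-strongly convex function $f_\omega$ on $X_\omega$ with a $\frac32$-Lipschitz gradient, such that $f_\omega(0)=0$ and*

$$\nabla f_\omega(x)=x+\nabla P_k(x)\qquad(x\in\Omega_k,\ 1\le k\le E+1).$$

*In particular, its minimizer is $0$.*

*Proof.* See Appendix B.2.

### 3.4 Weights and the full objective

Give labels and words the weights

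$$\pi(J)=\frac14\prod_{m=1}^M\frac1{22\,j_m^{1.1}},\qquad\pi(\omega)=\frac12\prod_{k=1}^E\pi(J_k).$$

Since $\sum_jj^{-1.1}\le11$, the label weights sum to at most $1/2$ and the word weights sum to at most one.

The full space consists of families $x=(x_\omega(\lambda))$ with $x_\omega(\lambda)\in X_\omega$. Its norm and objective are

$$\|x\|^2=\sum_\omega\pi(\omega)\int\|x_\omega(\lambda)\|^2\,d\bar\nu,\qquad f(x)=\sum_\omega\pi(\omega)\int\lambda f_\omega\bigl(x_\omega(\lambda)\bigr)\,d\bar\nu.\tag{3.4}$$

Integrating the quadratic upper and lower bounds of the components shows that $f$ is $\lambda_0/2$-strongly convex and $3/2$-smooth. Its gradient acts componentwise. Every component starts at $(1,0,\dots,0)$, so $x^*=0$ and $0<\|x_0\|\le1$. Nothing in (3.4) depends on the stepsizes.

## 4 Main lower-bound analysis

The analysis follows one epoch, then one curvature, and finally the average over curvatures.

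### 4.1 The gain at a fixed curvature

**Lemma 3 (One epoch).** *Fix $\lambda$ and indices $-1\le s_0<s_1<\dots<s_M<\tau$. Put $A_m=\sum_{s_{m-1}<t\le s_m}a_t$, and suppose that*

$$a_{s_m}\ge K,\quad A_m\le2^{M-m+1}qN\quad(1\le m\le M),\qquad\sum_{s_M<t<\tau}a_t\le qK,\qquad a_\tau\ge N.$$

*Then some label $J$ of length $M$, with $j_m\le CA_m/K$, has the following property. Start (3.2) with potential $\rho_J$ at $(p_{\rm in},0)$, $p_{\rm in}\ne0$, and take steps $s_0+1,\dots,\tau$. Before each step, $p\ne0$ and $\|y\|\le\|p\|$. After the last step,*

$$\|y\|\ge2\|p\|,\qquad\|y\|\ge\frac{q^8}4\,\|p_{\rm in}\|\prod_{s_0<t\le\tau}|1-h_t\lambda|.$$

*Proof.* See Appendix C.1.

An epoch gains about $q^{16}$ in squared norm. A typical guess costs at most $q^{13}$. The next lemma accounts for all epochs, including the irregular ones. Define

$$\Gamma(\lambda)=\frac12\,q^{\,2D-15U-48\mathcal L}\prod_{t<T}\min\{|1-h_t\lambda|,\,5/\lambda_0\}^2,$$

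with $\Gamma=0$ at the points $1/h_t$.

**Lemma 4 (One curvature).** *For each $\lambda\in[\lambda_0,1]$ there is a word $\omega$ such that $T$ gradient steps on $\lambda f_\omega$ from $(1,0,\dots,0)$ end at a point $x$ with $\pi(\omega)\|x\|^2\ge\Gamma(\lambda)$. The word has at most $T$ labels, each of length at most $T$.*

*Proof.* See Appendix C.2.

### 4.2 A lower bound for every stepsize sequence

The factor $q^{2D}$ breaks the balance in (1.2). Lemma 1 shows that the other two terms in the exponent cannot restore it.

**Lemma 5 (The average gain).** *For sufficiently large $q$ there is $\alpha\in(1/2,3/4]$ such that, for every $\lambda_0$ and every stepsize sequence,*

$$\int\Gamma\,d\bar\nu\ge\exp\bigl(-C_q(1+T\lambda_0^\alpha)\bigr).$$

*Proof.* See Appendix C.3.

**Theorem 1 (No stepsize sequence attains the accelerated rate).** *There are absolute constants $\alpha>1/2$ and $C_*\ge1$ with the following property. Let $L,\mu>0$ and $\kappa=L/\mu\ge6$.*

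*(i) All horizons. There are an $L$-smooth, $\mu$-strongly convex function on a separable Hilbert space and a point $x_0\ne x^*$ such that, for every real sequence $(h_t)$ and every $T\ge0$,*

$$\|x_T-x^*\|^2\ge\frac1{C_*}\exp\Bigl(-\frac{C_*T}{\kappa^\alpha}\Bigr)\|x_0-x^*\|^2.\tag{4.1}$$

*(ii) Finite dimension. For every $n$ there is such a function on some $\mathbb R^d$ for which (4.1) holds for every real sequence and every $T\le n$.*

*Proof.* See Appendix C.4.

Reducing the squared distance by a factor $\varepsilon$ therefore takes at least $C_*^{-1}\kappa^\alpha\log(1/(C_*\varepsilon))$ steps. By comparison, ELENCHUS reaches relative objective gap $\varepsilon$ in $O(\sqrt\kappa\,[\log(1/\varepsilon)+\log^2\kappa])$ steps without knowing either curvature constant [1, Theorem 3]. For large $\kappa$, momentum without prior information thus beats gradient descent with complete information by a power of $\kappa$.

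**Corollary 1 (Convex objectives).** *There is an absolute constant $c_*>0$ such that, for every $T\ge1$, some $L$-smooth convex function on some $\mathbb R^d$ and some $x_0\ne x^*$ satisfy*

$$\min_{t\le T}f(x_t)-f^*\ge c_*\,\frac{L\|x_0-x^*\|^2}{T^{1/\alpha}}$$

*for every real stepsize sequence.*

*Proof.* See Appendix C.4.

## 5 An explicit exponent for rules without trial evaluations

The difference $\alpha-1/2$ in Theorem 1 is tiny. A much larger gap holds for a narrower class. Call a rule *history-based* if it computes $h_t\ge0$ deterministically from $(x_s,f(x_s),\nabla f(x_s))_{s\le t}$. It may also know $L$, $f^*$, the initial distance and the horizon. This class contains the rules in [11–13] when they are run without line search.

Against such a rule, a new piece of the function can be placed after a long step has been announced. Only the waiting time until the next long step must be guessed.

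**Theorem 2 (History-based rules).** *There is a separable Hilbert space such that, for every $T\ge1$ and every history-based rule on it, some $1$-smooth convex function and some start with $\|x_0-x^*\|=1$ satisfy*

$$f(x_T)-f^*\ge c\,T^{-12/7}.$$

*Proof.* See Appendix D.

## 6 Conclusion

No choice of stepsizes gives gradient descent the dimension-free complexity of momentum methods. The obstruction is nonlinear, since it disappears on quadratics. It persists when the stepsizes are optimized with full knowledge of the objective.

The best exponent remains open. Theorem 1 and the silver schedule place it strictly above $1/2$ and at most $0.787$. The dimension in Theorem 1(ii) is very large. The results do not cover outputs that combine several iterates, or methods that keep momentum for a bounded number of steps with arbitrary coefficients.

## A Proof for Section 2

*Step 1 (one step).* For $X\ge8$,

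$$\int_{\lambda_0/2}^\infty\log(1+a_t/X)\,d\nu\le C\,\frac{\log X}X\,\bar h_t^\alpha.\tag{A.1}$$

To see this, put $u=h_t\lambda$. If $|h_t|>4/\lambda_0$, then $|u|>2$ and $a_t\le2$ on the range of integration, whose mass is at most $C\lambda_0^{-\alpha}$.

Otherwise $|h_t|^\alpha\le C\bar h_t^\alpha$. Change variables to $|u|$, which extracts the factor $|h_t|^\alpha$. Outside $u\in[1/2,2]$ we have $a_t\le2\min\{|u|,1\}$, contributing $C/X$. Inside that interval $a_t\le2/|1-u|$, contributing $C\log X/X$. This proves (A.1), and the choice $X=qN$ bounds the integral of $\mathcal L$.

If $h_t<0$, then $a_t<1$. If $h_t>0$, then $a_t\ge X$ means $u\in[X/(X+1),X/(X-1)]$. Hence

$$h_t^\alpha/X\le\nu\{a_t\ge X\}\le3h_t^\alpha/X.\tag{A.2}$$

*Step 2 (nearby curvatures).* Let $t$ be isolated, and fix $\lambda\in[\lambda_0,1]$ at which it is deep and unprepared. Its *run* is the maximal interval of steps immediately before $t$ on which $a_r(\lambda)<K$. Either the run reaches back to the start of the schedule, or its sum of $a_r(\lambda)$ exceeds $qK$.

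Let $W_t=\{\lambda':a_t(\lambda')\ge8K\}$, a subset of $[\lambda_0/2,\infty)$. For $\lambda'\in W_t$, both $\lambda/\lambda'$ and $\lambda'/\lambda$ are within $1/(2K)$ of one. The formula for $a_r$ gives

$$\frac1{a_r(\lambda')}\le\frac2{a_r(\lambda)}+\frac1{2K},$$

and the same inequality with the two curvatures exchanged. Every step $r$ in the run therefore satisfies

$$a_r(\lambda)/3\le a_r(\lambda')<4K.$$

*Step 3 (packing).* Fix $\lambda'$. The runs of the isolated steps with $\lambda'\in W_t$ are disjoint, since none contains a step with $a_r(\lambda')\ge8K$. At most one reaches back to the start. Thus

$$\#\{t\text{ isolated}:\lambda'\in W_t\}\le1+\frac3{qK}\sum_r\min\{a_r(\lambda'),4K\}.$$

Integrate over $[\lambda_0/2,\infty)$. Using $\min\{a,X\}\le2X\log(1+a/X)$, (A.1) and (A.2), we obtain

$$\sum_{t\text{ isolated}}h_t^\alpha\le CK\lambda_0^{-\alpha}+\frac{C\log q}q\sum_r\bar h_r^\alpha.$$

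By (A.2), the integral of $U$ is at most $3/N$ times the left side. Since $K\le N$, Lemma 1 follows. ∎

## B Proofs for Section 3

### B.1 Proof of Lemma 2

*Step 1 (the potential).* Write $\rho=\rho_J$. Each term of (3.1) involves at most two scalar variables, and each variable occurs in at most three terms. Moreover,

$$\ell_{m+1}/\ell_m=4,\qquad\sum_mn_m\ell_m^2\le2q^{-24}.$$

The chain terms have second derivatives at most $C/K$. The last term has second derivatives at most $Cwq^{36}=Cq^{-6}$. Summing the terms gives

$$|\rho|+\|\nabla\rho\|+\|\nabla^2\rho\|\le Cq^{-6}.$$

All first and second derivatives involving $z_{m,j}$ vanish when $|z_{m,j}|>8\ell_m$. Those involving $\zeta$ vanish when $|\zeta|>3$. In any contraction of $z$ with these derivatives, we may therefore delete such coordinates. The remaining vector has norm at most $4$.

*Step 2 (the homogeneous extension).* For $R=\|p\|>0$ we have $\nabla_yP_J=R\nabla\rho(z)$ and $\nabla_pP_J=\delta(z)p$. Their differentials are

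$$\nabla\rho\,dR+\nabla^2\rho\,(dy-z\,dR),\qquad\delta\,dp+\frac pR\,\langle\nabla\rho-\nabla^2\rho\,z,\ dy-z\,dR\rangle.$$

By Step 1 the Hessian has norm at most $Cq^{-6}$. Also $|P_J|\le CR^2$ and $\|\nabla P_J\|\le CR$, so the gradient extends continuously by zero to $\{p=0\}$. A segment either lies in this subspace or meets it at most once. Integration along segments gives the Lipschitz bound. ∎

### B.2 Proof of Proposition 1

*Step 1 (separation).* Let $x\in\Omega_k$ and $x'\in\Omega_{k'}$ with $k<k'$, and put $\Delta=\|x-x'\|$. The function $2\|p_k\|-\|y_k\|$ is $\sqrt5$-Lipschitz. It is at least $\|x\|/\sqrt2$ at $x$ and nonpositive at $x'$. Hence $\|x\|\le4\Delta$ and $\|x'\|\le5\Delta$. In particular, distinct regions meet only at the origin.

*Step 2 (two-point inequalities).* Take $q$ so large that the constant $\eta$ in Lemma 2 is at most $1/500$. On $\Omega_k$ define $P=P_k$ and $G_P=\nabla P_k$. For any two points of the union of the regions,

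$$|P(x)-P(x')-\langle G_P(x'),x-x'\rangle|\le26\eta\Delta^2,\qquad\|G_P(x)-G_P(x')\|\le9\eta\Delta.$$

Within one region this follows from Lemma 2. Across regions it follows from Step 1 and the bounds $|P(x)|\le\eta\|x\|^2/2$ and $\|G_P(x)\|\le\eta\|x\|$.

Put $F(x)=\frac14\|x\|^2+P(x)$ and $G(x)=\frac12x+G_P(x)$. Since $\frac14-26\eta\ge\frac12(\frac12+9\eta)^2$,

$$F(x)\ge F(x')+\langle G(x'),x-x'\rangle+\tfrac12\|G(x)-G(x')\|^2.\tag{B.1}$$

*Step 3 (extension).* Taking the supremum over the union of the regions, define

$$\phi(g)=\sup_x\bigl\{\langle g,x\rangle-F(x)+\tfrac12\|g-G(x)\|^2\bigr\}.$$

By (B.1), the supremum at $g=G(x')$ is attained at $x'$. Thus $\phi$ is proper, closed and $1$-strongly convex, and $x'\in\partial\phi(G(x'))$. Its conjugate $\phi^*$ is convex and $1$-smooth, with value $F(x')$ and gradient $G(x')$ at $x'$. Take $f_\omega=\phi^*+\frac14\|\cdot\|^2$. ∎

## C Proofs for Section 4

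### C.1 Proof of Lemma 3

*Step 1 (an auxiliary run).* Call the steps $s_{m-1}<t\le s_m$ *stage $m$*. Run (3.2) in stage $m$ with the potential

$$\rho^{(m)}(z)=\sum_{i\le m}\frac{20\ell_i^2}K\,\mathcal C(v_i;1).$$

After step $s_M$, use $\rho^{(M)}+w\Phi(\zeta)$, where $\rho^{(0)}=0$. This run does not depend on $j_1,\dots,j_M$.

By (C1), throughout stage $m$,

$$|\delta|+\|\nabla\rho^{(m)}\|\le\frac CK\,8^{(m-M)/2}q^{-12}.$$

Since $A_m\le2^{M-m+1}q^{11}K$, multiplying this bound by $A_m$ gives at most $C2^{(m-M)/2}/q$. After step $s_M$, the corresponding quantity is at most $Cw$, and $wqK=1/q$. Summing, with $\rho$ the potential in use at step $t$,

$$\sum_{s_0<t<\tau}a_t\bigl(|\delta_t|+\|\nabla\rho\|\bigr)\le C/q.$$

For large $q$, every product of the factors $|1-\theta_t\delta_t|$ over an interval of steps before $\tau$ lies in $[1/2,2]$. By (3.2) and (3.3), $p\ne0$ and $\|z\|\le C/q$ before every step through $\tau$.

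*Step 2 (choosing the label).* Chain $m$ is zero when stage $m$ begins. From then on its coordinates obey

$$v_{m,j}^+=\pm\frac{v_{m,j}-(20\theta_t/K)\,\partial_j\mathcal C(v_m;1)}{|1-\theta_t\delta_t|}.\tag{C.1}$$

By (C2), coordinate $j\ge2$ stays zero until coordinate $j-1$ first exceeds one in magnitude. By (C1) and Step 1, it then needs steps with $\sum a_t\ge cK$ before it can exceed one itself. The same holds for coordinate $1$ from the start of the stage. These time intervals are disjoint, so at most $CA_m/K<n_m$ coordinates exceed one during the stage.

Let $j_m$ be the least index with $|v_{m,j_m}|<2$ immediately before step $s_m$. It exists, and $j_m\le CA_m/K$ because $A_m\ge K$.

*Step 3 (the switches).* Before step $s_m$, this coordinate never exceeded $6$ in magnitude. Otherwise (C1), (C.1) and Step 1 would keep it above $3$, contradicting its choice.

At step $s_m$, (C3) and $a_{s_m}\ge K$ make the numerator in (C.1) at least $18$ in magnitude. By (C1) and Step 1, the coordinate then stays at least $9$ in magnitude until step $\tau$.

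Consequently, near each point visited in stage $m$, the switches $\sigma_i$ equal one for $i<m$ and zero for $i\ge m$. The later chains are at zero, where their remaining terms vanish identically on a neighborhood. Hence $\rho_J=\rho^{(m)}$ near these points. After step $s_M$ all switches equal one. The auxiliary run is therefore the run with potential $\rho_J$.

*Step 4 (the last step).* Immediately before step $\tau$ we have $|\zeta|\le C/q$. Thus $\partial_\zeta\rho_J=w$ and

$$|\delta|\le w|\zeta|+Cq^{-24}/K\le Cw/q.$$

Equation (3.2) gives

$$\|y^+\|\ge|1-h_\tau\lambda|\,\|p\|\,(a_\tau w-1),\qquad\|p^+\|\le|1-h_\tau\lambda|\,\|p\|\,(1+Ca_\tau w/q).$$

Since $a_\tau w\ge q^8$, we have $\|y^+\|\ge2\|p^+\|$ for large $q$. Step 1 also gives $\|p\|\ge\frac12\|p_{\rm in}\|\prod_{s_0<t<\tau}|1-h_t\lambda|$, which completes the proof. ∎

### C.2 Proof of Lemma 4

Assume that $\lambda$ differs from every $1/h_t$, since otherwise $\Gamma(\lambda)=0$.

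*Step 1 (ends of epochs).* Let $t_1<\dots<t_D$ be the deep steps, and put $t_0=-1$. Let $b_i$ be the least nonnegative integer such that

$$\sum_{t_{i-1}<t\le t_i}a_t\le2^{b_i}qN.$$

For $x>1$ we have $\lceil\log_2x\rceil\le3\log(1+x)$. Subadditivity of $\log(1+x)$ therefore gives $\sum_ib_i\le3\mathcal L$.

Call an index $i$ *blocked* if $i'\le i<i'+b_{i'}$ for some $i'$. At most $\sum_ib_i$ indices are blocked. End an epoch at each deep step that is prepared and whose index is not blocked. The number $E$ of epochs satisfies

$$E\ge D-U-\sum_ib_i.\tag{C.2}$$

*Step 2 (stages).* Consider an epoch ending at $\tau=t_i$. Let the previous one end at $s_0=t_{i_0}$, with $i_0=0$ for the first epoch. Let $s$ be the last step before $\tau$ with $a_s\ge K$. Preparedness gives $\sum_{s<t<\tau}a_t\le qK$, and clearly $s\ge t_{i-1}$.

Take as stage ends $t_{i_0+1},\dots,t_{i-1}$, followed by $s$ if $s>t_{i-1}$. Then $s_M=s$, including when $M=0$. Stage $m$ lies in $(t_{i'-1},t_{i'}]$ for $i'=i_0+m$. Since $i$ is not blocked,

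$$b_{i'}\le i-i'\le M-m+1.$$

Lemma 3 therefore applies and gives a label with $j_m\le Cq^{11}2^{b_{i'}}$. For large $q$,

$$22\,j_m^{1.1}\le q^{13}e^{b_{i'}}.\tag{C.3}$$

Each index $i'$ is used by at most one stage in the whole schedule.

*Step 3 (the trajectory).* Let $\omega$ list these labels. The starting point lies in $\Omega_1$. During epoch $k$, equation (3.2) multiplies $p_k$ by scalars, which preserves the inequalities for the earlier blocks. The later blocks remain zero.

Lemma 3 and Proposition 1 show by induction that the trajectory stays in $\Omega_k$ and enters $\Omega_{k+1}$ at the epoch's last step. After the final epoch it stays in $\Omega_{E+1}$, where each step multiplies it by $1-h_t\lambda$.

*Step 4 (gain and weight).* Each epoch contributes an extra factor $q^{16}/16$ to the squared norm and a factor $1/4$ to the weight. Their product is at least $q^{15}$. Including (C.3),

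$$\pi(\omega)\|x\|^2\ge\frac12\,q^{15E-13D}\,e^{-\sum_ib_i}\prod_{t<T}(1-h_t\lambda)^2.$$

Now use (C.2), $e\le q$ and $\sum_ib_i\le3\mathcal L$. ∎

### C.3 Proof of Lemma 5

*Step 1 (choosing the exponent).* Put $I_\alpha(x)=\int_x^\infty\log|1-u|\,u^{-1-\alpha}du$. Then $I_{1/2}(0)=0$. Indeed, after substituting $u=s^2$, the integrand has the antiderivative

$$-\frac{2\log|1-s^2|}s+2\log\Bigl|\frac{1-s}{1+s}\Bigr|,$$

which is continuous at $1$ and vanishes at $0$ and $\infty$.

The integrand of $I_\alpha$ is negative on $(0,2)$ and positive beyond $2$. Hence $I_{1/2}(x)>0$ for $x>0$. By continuity, there is an absolute $c_0>0$ such that $I_\alpha\ge c_0$ on $[1/2,4]$ for all $\alpha$ near $1/2$. Choose such an $\alpha>1/2$ that also satisfies

$$2I_\alpha(0)\ge-\frac{\log q}N.$$

*Step 2 (one step).* Define

$$\varphi_t(\lambda)=2\log\min\{|1-h_t\lambda|,5/\lambda_0\}+2(\log q)\,\mathbf 1\{a_t\ge N\}.$$

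We claim that

$$\int_{\lambda_0}^1\varphi_t\,d\nu\ge\frac{\log q}N\,\bar h_t^\alpha-C\log\bigl(q(1+\bar h_t^\alpha)\bigr).\tag{C.4}$$

If $|h_t|>4/\lambda_0$, then $\varphi_t\ge2\log3$ on $[\lambda_0,1]$. This interval has mass at least $c\lambda_0^{-\alpha}$, so (C.4) holds for large $q$.

Otherwise the cap $5/\lambda_0$ is inactive on $[\lambda_0,1]$. Remove it and extend the integral to $[\lambda_0,\infty)$. The added part is at most $C\log(q(1+\bar h_t^\alpha))$. The extended integral is at least $|h_t|^\alpha$ times the following quantity:

- If $0<h_t\lambda_0\le1/2$, it is $2I_\alpha(0)+2(\log q)/N$. Here we use (A.2) and the negativity of $\log|1-u|$ on $(0,1/2]$.
- If $1/2\le h_t\lambda_0\le4$, it is $2c_0$.
- If $h_t<0$, it is $2\int_4^\infty\log(1+u)\,u^{-7/4}du$.

Each quantity is at least $(\log q)/N$ for large $q$. This proves (C.4).

*Step 3 (summation).* We have

$$\log\Gamma=\sum_t\varphi_t-(15U+48\mathcal L)\log q-\log2.$$

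Apply (C.4) and Lemma 1. For large $q$, the term $C(\log q)^2/(qN)$ is at most $(\log q)/(2N)$. Therefore

$$\int_{\lambda_0}^1\log\Gamma\,d\nu\ge-C_q\lambda_0^{-\alpha}+\sum_{t<T}\Bigl[\frac{\log q}{2N}\,\bar h_t^\alpha-C\log\bigl(q(1+\bar h_t^\alpha)\bigr)\Bigr].$$

Each bracket is at least $-C_q$. Divide by $\nu([\lambda_0,1])\ge c\lambda_0^{-\alpha}$ and apply Jensen's inequality. ∎

### C.4 Proofs of Theorem 1 and Corollary 1

*Step 1 (all horizons).* Fix $q$ large enough for the preceding arguments, and take $\alpha$ from Lemma 5. Both are now absolute constants. Put $\lambda_0=3/\kappa$. The objective (3.4) has the required ratio of curvature constants, and multiplying it by a positive constant only rescales the stepsizes.

Gradient descent acts separately on its components. Lemmas 4 and 5 give

$$\|x_T\|^2\ge\int\Gamma\,d\bar\nu\ge\exp\bigl(-C_q(1+T\lambda_0^\alpha)\bigr).$$

Since $x^*=0$ and $\|x_0\|\le1$, part (i) follows.

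*Step 2 (finite dimension).* For $T\le n$, Lemma 4 uses only finitely many words. Discard the others.

Apart from its factor $1/2$, the function $\Gamma$ is a product of $T$ factors. Each is one of two fixed functions of $h_t\lambda$, according to whether step $t$ is isolated. Both functions are bounded and have bounded variation on $\mathbb R$. The total variation of $\Gamma$ is therefore at most a number $B(n,\kappa)$ independent of the stepsizes.

Split $[\lambda_0,1]$ into $G$ intervals of equal $\bar\nu$-mass, and replace $\bar\nu$ by the uniform measure on one point from each. The integral of $\Gamma$ changes by at most $B(n,\kappa)/G$. For large $G$, this loses at most half of the bound in Step 1, simultaneously for all schedules and all $T\le n$. The resulting space is finite-dimensional. This proves part (ii).

*Step 3 (convex objectives).* Apply part (ii) with $n=T$ and $\kappa=6T^{1/\alpha}$. Then use $f(x_t)-f^*\ge\frac\mu2\|x_t-x^*\|^2$. ∎

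## D Proof of Theorem 2

*Step 1 (a family of chains).* Put $\alpha_1=7/12$, $u_0=1.42$ and $\beta_0=T^{-12/7}/100$. Let $\beta$ have density proportional to $\beta^{-1-\alpha_1}$ on $[\beta_0,1/50]$. Given $\beta$, let $\tau_1,\dots,\tau_{T+1}$ be independent with density $\frac12\beta^3\tau^2e^{-\beta\tau}$ on $(0,\infty)$. For $s\ge0$,

$$\mathbb E[\tau^{-2}\mathbf 1\{\tau\ge s\}\mid\beta]=\tfrac12\beta^2e^{-\beta s},\qquad\mathbb E[\tau^{-2}(\tau-s)_+\mid\beta]=\tfrac12\beta e^{-\beta s}.\tag{D.1}$$

Work in the space of square-integrable $\mathbb R^{T+2}$-valued functions of these variables, identified isometrically with $\ell_2$. Define $H_g(v)=\int_0^{v_+}\min\{s/4,g\}\,ds$. The objective will be

$$f(x)=\mathbb E\sum_kH_{g_k}\bigl(x^k-x^{k+1}-c_k\bigr),\qquad c_k\ge0.$$

It is convex, $1$-smooth and nonnegative, and it vanishes at $x^*=0$. The start is the constant function $(1,0,\dots,0)$.

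*Step 2 (answering the rule).* Initially only term $1$ is present, with $c_1=0$ and $g_1=1/(2\tau_1)$. Call step $t$ *long* for a sample if $\beta h_t>u_0$. When the rule announces the sample's $k$th long step, add term $k+1$ with

$$c_{k+1}=x_t^{k+1},\qquad g_{k+1}=\frac{h_tg_k}{2\tau_{k+1}}.$$

Up to this time, coordinate $k+1$ has been nondecreasing from zero, and coordinate $k+2$ has been zero. The new term and its gradient therefore vanish at $x_0,\dots,x_t$. All answers agree with the final objective. The resulting stepsizes are deterministic numbers, common to all samples.

*Step 3 (the final value).* Fix $\beta$, and suppose that there are $r$ long steps. They split the remaining steps into $r+1$ consecutive groups, with total lengths $s_1,\dots,s_{r+1}$. Consider samples with $\tau_k\ge s_k+2$ for all $k\le r+1$.

We show inductively that the argument of term $k$ equals $2g_k\tau_k$ at the start of group $k$. This holds for $k=1$. Within the group, a step of length $h$ lowers the argument by at most $2hg_k$, because term $k-1$ can only raise it and term $k+1$ is absent. The argument thus stays at least $2g_k(\tau_k-s_k)\ge4g_k$, where $H_{g_k}'=g_k$. The next long step raises $x^{k+1}$ by exactly $h_tg_k=2g_{k+1}\tau_{k+1}$, which closes the induction.

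Since $H_g(v)\ge g(v-4g)$, the last term has final value at least $2g_{r+1}^2(\tau_{r+1}-s_{r+1}-2)$. By independence and (D.1), the conditional expectation of the final value is at least

$$\frac\beta4\,e^{-\beta(s_{r+1}+2)}\prod_{k=1}^re^{-\beta(s_k+2)}\prod_{t\text{ long}}\frac{(\beta h_t)^2}8\ \ge\ \frac\beta5\exp\sum_{t<T}\psi(\beta h_t),$$

where

$$\psi(u)=\begin{cases}-u,&u\le u_0,\\-u_0+2\log(u/u_0),&u>u_0.\end{cases}$$

Here we used $\beta\le1/50$ and $e^{-0.04}/8\ge e^{-u_0}/u_0^2$.

*Step 4 (averaging).* Integration by parts gives

$$I:=\int_0^\infty\psi(u)\,u^{-1-\alpha_1}du=\frac{u_0^{-\alpha_1}}{\alpha_1}\Bigl(\frac2{\alpha_1}-\frac{u_0}{1-\alpha_1}\Bigr)>0,$$

since $24/7>3.408$. On $(0,\infty)$ the function $\psi$ changes sign once, from negative to positive.

If $h\beta_0$ lies beyond this sign change, the integral of $\psi(h\beta)\beta^{-1-\alpha_1}$ over $[\beta_0,1/50]$ is nonnegative. Otherwise its integral over $[\beta_0,\infty)$ is at least $Ih^{\alpha_1}$, and the part beyond $1/50$ is at most $C\log(2+h)$. In both cases the integral over $[\beta_0,1/50]$ is at least $-C$.

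The normalizing mass of the density of $\beta$ is at least $c\beta_0^{-\alpha_1}\ge cT$. Jensen's inequality now gives

$$f(x_T)\ge\frac{\beta_0}5\,e^{-C}\ge c\,T^{-12/7}.\qquad∎$$
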